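\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\C{{\mathbf{C}}}
\def\bC{{\mathbf{\overline{C}}}}
\def\Re{{\mathrm{Re}\,}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\begin{document}
\title{Borel directions of a meromorphic function and of its derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
A question asked by G. Valiron in 1928 is answered in the negative:
for every $\rho\in(0,\infty)$ there is a meromorphic function of order
$\rho$ which has no Borel direction in common with its derivative.
\end{abstract}

Let $f$ be a transcendental meromorphic function in $\C$, and consider the
family $\{f(\lambda z):\lambda\geq 1\}$ in $\C^*$. If this family is not normal
at a point $e^{i\theta}$, then by Montel's theorem the ray $\arg z=\theta$ is a
{\em Julia direction}: in every sector containing it, $f$ takes all values,
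with at most two exceptions, infinitely often.

The functions for which the family is normal everywhere were determined by
A.~Ostrowski \cite{O}, and A.~Eremenko \cite{E} extended this description to
holomorphic curves; see also \cite{E2}. All these functions satisfy
$T(r,f)=O(\log^2r)$. So for a function of positive order normality fails on some
rays, and the problem is to locate them.

Suppose that $f$ has order $\rho\in(0,\infty)$. Let $n(r,\theta,\epsilon,a)$ be
the number of solutions of $f(z)=a$ with $|z|\leq r$ and
$|\arg z-\theta|<\epsilon$. The ray $\arg z=\theta$ is a {\em Borel direction}
of $f$ if for every $\epsilon>0$
$$\limsup_{r\to\infty}\frac{\log n(r,\theta,\epsilon,a)}{\log r}=\rho$$
for all $a\in\bC$ with at most two exceptions. G.~Valiron \cite{V} proved that
such a ray always exists. The derivative $f'$ has the same order as $f$, and
Valiron asked {\em whether $f$ and $f'$ always have a common Borel direction.}

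A.~Rauch \cite{R} and C.-T.~Chuang \cite{Ch} gave affirmative answers under
assumptions on exceptional values. H.~Milloux \cite{M} proved that the answer is
affirmative for entire functions, and G.~Zhang \cite{Zh} extended this to
meromorphic functions for which $\infty$ is a Borel exceptional value. Accounts of
the problem and further partial results are in the books \cite{Y,Z}. To our
knowledge, the general case has remained open.

Here we show that the answer is negative, for every order $\rho\in(0,\infty)$.

Like Ostrowski's functions, our function consists of blocks separated by wide
rings in which it is close to a monomial. It is so large that its $a$-points lie
next to its zeros, and the $a$-points of $f'$ lie next to its critical points.
To have positive order, the blocks must contain geometrically growing numbers of
zeros, and many more zeros than poles. The difficulty is to send almost all the
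resulting critical points in a direction where there are no zeros.
Lemma~\ref{lemma1} collects them at one point, and Lemmas~\ref{lemma2} and
\ref{lemma3} move this point aside. Building functions from line complexes and
quasiconformal maps is a classical method, see \cite[Ch.~7]{GO} and \cite{D,B};
Lemma~\ref{lemma1} is an instance of it.
\vspace{.1in}

We use the measurable Riemann mapping theorem with parameters \cite{AB}, and two
further facts. First, if a quasiconformal homeomorphism $\omega$ of $\C$ fixes two
given points and its Beltrami coefficient $\mu$ has norm $\kappa\leq1/2$, then
\begin{equation}\label{small}
|\omega(z)-z|\leq C\kappa(1+|z|)^3,
\end{equation}
where $C$ depends only on the two points. Indeed, the normalized solution with
coefficient $\tau\mu/\kappa$ is holomorphic in $\tau$. For $|\tau|\leq1/2$ it is
$3$-quasiconformal, hence $O((1+|z|)^3)$, and the Schwarz lemma gives
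(\ref{small}).

The second fact is the theorem of Teichm\"uller, Wittich and Belinskii
\cite[Ch.~V, \S6]{LV}: {\em if $\omega$ is a quasiconformal homeomorphism of $\C$
and $\int_{|z|>1}|\mu||z|^{-2}dxdy<\infty$, then $\omega(z)/z$ has a finite
non-zero limit as $z\to\infty$.}
\vspace{.1in}

Take three flat half-infinite cylinders $D_0,D_1,D_\infty$ of circumferences
$2\pi e_v$, where
$$(e_0,e_1,e_\infty)=(1,3,3).$$
Glue their boundaries isometrically to a graph with two vertices and three edges
$\gamma_0,\gamma_1,\gamma_\infty$ of lengths $5\pi,\pi,\pi$, so that $D_v$ is
bounded by the two edges other than $\gamma_v$. Close the end of $D_v$ by a point,
called its {\em center} and denoted by $v$. The result is a Riemann surface $S$,
conformally a sphere. It has an anticonformal involution which exchanges the two
vertices and preserves each edge and each $D_v$.

Let $y$ be the flat distance to the graph. Let $\phi_v$ be a conformal map of the
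closed cell $D_v$ onto the closed unit disc with $\phi_v(v)=0$, so that
$|\phi_v|=e^{-y/e_v}$. Its rotation will be fixed in the next proof.

The set $\{Ny\leq2\pi\}$ has flat area $O(1/N)$. Near a vertex a conformal
coordinate is the power $2/3$ of a flat one, so the density of the spherical area
with respect to the flat area is square integrable there. Therefore
\begin{equation}\label{area}
\mbox{the spherical area of }\{Ny\leq2\pi\}\mbox{ is }O(N^{-1/2}).
\end{equation}

\begin{lemma}\label{lemma1}
For every odd $N$ there is a quasiregular map $F_N:S\to\bC$ of degree $(7N-1)/2$,
with dilatation bounded independently of $N$, which has the following properties
with an absolute constant $c_0>0$.

\noindent
(i) On the set $Ny\geq2\pi$, the map $F_N$ equals $\phi_0^N$ in $D_0$,
$1+\phi_1^{3N}$ in $D_1$, and $\phi_\infty^{-3N}$ in $D_\infty$.

\noindent
(ii) On the set $Ny\leq2\pi$ we have $|F_N|\geq c_0$, except within distance
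$\pi/N$ of $\gamma_0$, where $F_N$ has $(5N-1)/2$ zeros.

\noindent
(iii) If $Ny(x)\leq3\pi$ and $F_N(x)\neq\infty$, then there is a continuous branch
of $F_N^{-1}$ in the disc $|w-F_N(x)|<c_0$, which sends the center to $x$ and
takes values in $\{Ny\leq4\pi\}$.
\end{lemma}

{\em Proof.} The three lunes
$$W_0=\{|w|\leq1,\ \Re w\leq1/2\},\qquad W_1=\{|w-1|\leq1,\ \Re w\geq1/2\},$$
$$W_\infty=\{|w|\geq1,\ |w-1|\geq1\}$$
tile $\bC$. Any two of them have a common side, which joins $\zeta=e^{\pi i/3}$
to $\overline\zeta$. Let $P$ be the vertex of $S$ around which
$D_0,D_1,D_\infty$ have the same cyclic order as $W_0,W_1,W_\infty$ have around
$\zeta$. Normalize $\phi_v(P)=1$.

Fix sense-preserving bi-Lipschitz maps $\beta_v$ of the closed unit disc onto
$W_v$, with the spherical metric on $W_v$, such that $\beta_v(1)=\zeta$,
$\beta_v(-1)=\overline\zeta$, each half of the unit circle is mapped with constant
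speed, and
$$\beta_0(w)=w,\quad\beta_1(w)=1+w,\quad\beta_\infty(w)=1/w
\quad\mbox{for}\quad|w|\leq e^{-2\pi}.$$

Multiply the flat metric by $N$, and divide the edges into segments of length
$\pi$. Each edge has an odd number of segments, and we number them starting from
$P$. On each even segment place a flat square which has this segment as a
diagonal. Removing the interiors of the squares from $D_v$, we obtain a cylinder
$D_v'$ with triangular notches of height $\pi/2$. Let $h_v:D_v'\to D_v$ be the
homeomorphism which preserves each generator of the cylinder, is the identity
above height $2\pi$, and is affine on each generator below this height. It is
bi-Lipschitz with an absolute constant. Put
$$F_N=\beta_v\circ\phi_v^{Ne_v}\circ h_v\quad\mbox{on}\quad D_v'.$$

The odd segments and the notches on $\partial D_v'$ are mapped with constant speed
onto the sides of $W_v$, and the two sides alternate as we go around
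$\partial D_v'$. The division points of an edge go alternately to $\zeta$ and
$\overline\zeta$. By the choice of $P$, the first segment of the common edge of
$D_u$ and $D_v$ goes to the common side of $W_u$ and $W_v$, under either
definition. The same then holds for all odd segments of this edge, so the
definitions agree there.

The boundary of a square on $\gamma_v$ is mapped homeomorphically onto
$\partial W_v$. We extend $F_N$ to a sense-preserving bi-Lipschitz map of the
square onto $W_v$. Up to isometries there are finitely many boundary maps, and we
use one fixed extension for each.

So $F_N$ is quasiregular with uniformly bounded dilatation, and (i) holds. At each
division point exactly three pieces meet, and they are mapped to the three
different lunes. Hence $F_N$ is a local homeomorphism away from the centers. The
only pieces mapped to $W_0$ are $D_0'$ and the $(5N-1)/2$ squares on $\gamma_0$.
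This gives (ii) and the degree.

To prove (iii), take $c_0\leq e^{-4\pi}$, and lift a segment of length less than
$c_0$ starting from $x$. The lift cannot cross any of the three rings
$3\pi\leq Ny\leq4\pi$, because by (i) the images of the two boundary circles of
such a ring are more than $e^{-4\pi}$ apart. So it stays in a compact set on which
$F_N$ is a local homeomorphism. Thus all radii of the disc can be lifted, and the
lifts define the required branch.
\vspace{.1in}

Next we remove most of $D_1$, and embed the rest of $S$ in the sphere in a new
way. For $0<s\leq1$ let
$$K_s=S\backslash\{x\in D_1:|\phi_1(x)|\leq s\}.$$
This is a Jordan region which contains the centers $0$ and $\infty$. It contains
$\gamma_0$ when $s<1$.

\begin{lemma}\label{lemma2}
There exist $s_0<1$, an injective holomorphic map $\sigma:K_{s_0}\to\bC$ with
$\sigma(0)=0$, $\sigma(\infty)=\infty$, and a point
$b\in\C^*\backslash\sigma(K_{s_0})$, such that the ray from $0$ through $b$ does
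not meet $\sigma(\gamma_0)$.
\end{lemma}

{\em Proof.} The region $K_1$ is bounded by $\gamma_0\cup\gamma_\infty$. The fixed
points of the involution form a cross-cut of $K_1$. It starts at the midpoint of
$\gamma_\infty$, passes through $0$ and then $\infty$, and ends at the midpoint of
$\gamma_0$.

Map one half of $K_1$ conformally onto a half-plane, so that the part of the
cross-cut between the centers $0$ and $\infty$ goes to the negative ray, from $0$
to $\infty$. By reflection we obtain a conformal map of $K_1$ onto
$\bC\backslash[x_1,x_3]$, continuous on $\overline{K_1}$. It sends
$\gamma_\infty$ onto $[x_1,x_2]$ and $\gamma_0$ onto $[x_2,x_3]$, where
$0<x_1<x_2<x_3$.

Choose an interval $[x-2\delta,x+2\delta]\subset(x_1,x_2)$. The function
$J(w)=w+\delta^2/(w-x)$ maps the exterior of the disc $|w-x|\leq\delta$
conformally onto the complement of this interval. Compose our map with
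$J^{-1}-J^{-1}(0)$. We get a conformal map $\sigma_1$ of $K_1$, continuous on
$\overline{K_1}$ and fixing $0$ and $\infty$. It sends $\gamma_0$ into the
positive ray, and it omits a disc. Let $b$ be a non-real interior point of this
disc.

Let $\psi_s$ be the conformal maps of the unit disc onto $K_s$, with
$\psi_s(0)=0$ and with a fixed argument of the derivative at $0$. As $s\to1$, the
parametrized Jordan curves $\partial K_s$ converge uniformly to $\partial K_1$.
By Rad\'o's theorem \cite[Theorem 2.11]{P}, $\psi_s\to\psi_1$ uniformly on the
closed disc. Hence the maps
$$\sigma_1\circ\psi_1\circ\psi_s^{-1}:K_s\to\sigma_1(K_1)$$
converge to $\sigma_1$ uniformly on $\overline{K_1}$, in the spherical metric.
Compose them with M\"obius transformations tending to the identity, so that they
fix $0$ and $\infty$. For $s$ close to $1$ the resulting map omits $b$, and the
image of $\gamma_0$ is disjoint from the ray through $b$. This proves the lemma.
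\vspace{.1in}

Now we fill the hole with a function which has its only zero at $b$. This function
will have poles, but the places where it is large can be kept off the ray through
$b$.

\begin{lemma}\label{lemma3}
There exist numbers $0<s'<s<1$, an odd integer $d$, an injective holomorphic map
$\sigma:K_{s'}\to\bC$ with $\sigma(0)=0$, $\sigma(\infty)=\infty$, and a function
$\Psi$ meromorphic near the closure of the Jordan region
$\Omega=\bC\backslash\sigma(\overline{K_s})$, such that:

\noindent
(i) $\Psi\circ\sigma=\phi_1^d$ on the ring $s'<|\phi_1|\leq s$;

\noindent
(ii) the only zero of $\Psi$ in $\overline\Omega$ is a point $b>0$;

\noindent
(iii) the positive ray is disjoint from the compact set
$$Z=\sigma(\gamma_0)\cup\{z\in\overline\Omega:|\Psi(z)|\geq1\}.$$
\end{lemma}

{\em Proof.} Start with $\sigma$, $s_0$ and $b$ from Lemma~\ref{lemma2}, and
choose $s_0<s_1<s<1$. Put $\phi=\phi_1\circ\sigma^{-1}$ and
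$$\Omega_1=\bC\backslash\sigma(\overline{K_{s_1}}),\qquad
\Omega=\bC\backslash\sigma(\overline{K_s}).$$
Then $b\in\Omega_1$, $\overline{\Omega_1}\subset\Omega$ and
$\overline\Omega\subset\C^*$. The curve $\Gamma=\partial\Omega_1$ is analytic.
Moving $b$ slightly, we may assume that the ray $\ell$ through $b$ meets $\Gamma$
transversally, at points $z_1,\ldots,z_p$. After a rotation, $b>0$.

Let $\chi$ be a conformal map of $\Omega_1$ onto the unit disc with $\chi(b)=0$.
It extends conformally across $\Gamma$. Fix an integer $k$ so large that for the
function
$$w=s_1\chi^k/\phi$$
the outward normal derivative of $\log|w|$ on $\Gamma$ is positive. Note that
$|w|=1$ on $\Gamma$. Let $E\subset\Omega$ be a thin closed ring around $\Gamma$,
on which $\phi$ and $\chi$ are univalent and zero-free. We take it so thin that
$\log|w|$ is comparable on $E$ to the signed distance to $\Gamma$, positive outside
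$\Omega_1$. Let $\eta:E\to[0,1]$ be a smooth function, equal to $1$ near $\Gamma$
and to $0$ near $\partial E$.

For a large odd $d$ and a constant $\alpha$ with $|\alpha|=1$, define
$$\Psi_0=\frac{\phi^d}{1+\eta\alpha w^{-d}}\quad\mbox{on }E\backslash\Omega_1,
\qquad
\Psi_0=\frac{\alpha^{-1}(s_1\chi^k)^d}{1+\eta\alpha^{-1}w^d}
\quad\mbox{on }E\cap\Omega_1.$$
Where $\eta=1$, these two formulas give the same meromorphic function. Extend
$\Psi_0$ by $\alpha^{-1}(s_1\chi^k)^d$ to the rest of $\Omega_1$, and by $\phi^d$
to the rest of a neighborhood of $\overline\Omega$. Its only zero is $b$.

In this proof, constants $c,c_1,c_2,\ldots$ are positive and do not depend on $d$.
On the support of $1-\eta$ the denominators are $1+O(e^{-cd})$ in the $C^1$ norm,
while $\phi'/\phi$ and $\chi'/\chi$ do not vanish. So $\Psi_0$ is quasiregular,
and its Beltrami coefficient $\mu$ is supported in $E$ and has norm $O(e^{-cd})$.

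For each $i$, the values of $\alpha$ with $|1+\alpha w(z_i)^{-d}|<1/p$ form an arc
of length at most $\pi/p$. So we can choose $\alpha$ such that
$$|1+\alpha w(z_i)^{-d}|\geq1/p,\quad 1\leq i\leq p.$$
Then $|1+\alpha w^{-d}|\geq1/(2p)$ in the discs $|z-z_i|\leq c_1/d$. Let $z$ be a
point of $E$ outside these discs, whose distance to $\ell$ is at most $d^{-2}$. By
transversality its distance to $\Gamma$ is at least $c_2/d$, when $d$ is large.
Hence $\left|\log|w(z)^{-d}|\right|\geq c_3$. In both cases
$|1+\alpha w^{-d}|\geq c_4$.

It follows that $|\Psi_0|=O(s^d)$ at all points of $\overline\Omega$ within distance
$d^{-2}$ of $\ell$. So for large $d$,
\begin{equation}\label{gap}
\mathrm{dist}\left(\ell,\{z\in\overline\Omega:|\Psi_0(z)|\geq1\}\right)\geq d^{-2}.
\end{equation}

Let $\omega$ be the quasiconformal homeomorphism of $\C$ with coefficient $\mu$
which fixes $0$ and $b$. By (\ref{small}), it moves the points of
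$\overline\Omega\cup\sigma(\gamma_0)$ by $O(e^{-cd})$. Fix $d$ so large that this
is less than $d^{-2}$ and less than the distance from $\ell$ to
$\sigma(\gamma_0)$. Replace $\sigma$ by $\omega\circ\sigma$, which is holomorphic
on $K_{s'}$ for $s'<s$ close to $s$, and put $\Psi=\Psi_0\circ\omega^{-1}$. Then
$\Psi$ is meromorphic, (i) and (ii) hold, and (iii) follows from (\ref{gap}).
\vspace{.1in}

We can now prove

\begin{theorem}
For every $\rho\in(0,\infty)$ there exist a function $f$ meromorphic in $\C$, with
$T(r,f)\asymp r^\rho$, and two open sets $U,V$ which cover the unit circle, such
that:

\noindent
a) $f(z)\to\infty$ as $z\to\infty$, $z/|z|\in U$;

\noindent
b) for every $a\in\C$, the equation $f'(z)=a$ has $O(\log r)$ solutions with
$|z|\leq r$, $z/|z|\in V$.

In particular, $f$ and $f'$ have no common Borel direction.
\end{theorem}

{\em Proof.} By a), $f$ has no Borel direction in $U$, and by b), $f'$ has none in
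$V$. So it is enough to construct $f$. We do this first for all sufficiently small
$\rho$.

Fix the objects of Lemma~\ref{lemma3}, and regard $y$ as a function on
$\bC\backslash\Omega$ by means of $\sigma$. Choose a small $\epsilon>0$ such that
the sector $|\arg z|\leq4\epsilon$ does not meet $Z$. Choose discs
$\Delta_0,\ldots,\Delta_l$ centered at $b$ and at the other zeros of $\Psi'$ in
$\Omega$. Their closures should be disjoint, lie in $\Omega$ and contain no poles
of $\Psi$, and $\Delta_0$, the disc centered at $b$, should lie in the sector
$|\arg z|<\epsilon/2$. Then
\begin{equation}\label{psi}
|\Psi|\geq c,\quad|\Psi'|\geq c\quad\mbox{on}\quad
\overline\Omega\backslash(\Delta_0\cup\ldots\cup\Delta_l).
\end{equation}
From now on $c$ and $C$ denote positive constants which may depend on these
choices, but not on the parameters $j$ and $t$ introduced below.

Let $N_0$ be an odd multiple of $d$, so large that $N_0y>5\pi$ on
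$\partial\Omega$, and put $N_j=3^jN_0$. For $N=N_j$ define
$$g_N=F_N\circ\sigma^{-1}\quad\mbox{on }\bC\backslash\Omega,\qquad
g_N=1+\Psi^{3N/d}\quad\mbox{on }\Omega.$$
The two formulas agree near $\partial\Omega$. So $g_N$ is a quasiregular map of
the sphere, of degree at most $CN$ and with uniformly bounded dilatation. It is
meromorphic outside the set $X_j=\{N_jy\leq2\pi\}$.

In fixed neighborhoods of $0$ and $\infty$ we have, respectively,
$$g_N(z)=\left(a_0ze^{u_0(z)}\right)^N\quad\mbox{and}\quad
g_N(z)=\left(a_\infty ze^{u_\infty(z)}\right)^{3N}.$$
Here $a_0,a_\infty\in\C^*$, the functions $u_0,u_\infty$ are holomorphic,
$u_0(0)=u_\infty(\infty)=0$, and none of these depends on $N$.

Let $t$ be a complex parameter with large real part, and put $R=e^{\Re t/2}$. Fix
a smooth function $\xi:(0,\infty)\to[0,1]$, equal to $0$ on $(0,2]$ and to $1$ on
$[3,\infty)$. In the last formulas replace
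$$u_0(z)\quad\mbox{by}\quad\xi(R|z|)u_0(z),\qquad
u_\infty(z)\quad\mbox{by}\quad\xi(R/|z|)u_\infty(z),$$
and denote the resulting map by $\tilde g_N$. It equals $(a_0z)^N$ for
$|z|\leq2/R$ and $(a_\infty z)^{3N}$ for $|z|\geq R/2$. The change introduces a
Beltrami coefficient $\mu_t$, supported in the rings $2/R\leq|z|\leq3/R$ and
$R/3\leq|z|\leq R/2$. This coefficient does not depend on $N$, and its norm is at
most $C/R$.

Put $A=\{1/R\leq|z|\leq R\}$, and define
$$L_0=1,\qquad L_{j+1}=L_j\left(e^ta_\infty/a_0\right)^{N_{j+1}},$$
\begin{equation}\label{G}
G(e^{jt}z)=L_j\,\tilde g_{N_j}(z),\qquad z\in A,\quad j\geq0.
\end{equation}
For $|z|\leq1/R$ set $G=\tilde g_{N_0}$. Since $N_{j+1}=3N_j$, the definitions on
adjacent rings give the same monomial near their common circle. So $G$ is
quasiregular in $\C$. For large $R$ we have
$|e^ta_\infty/a_0|\geq R^{3/2}$, and thus $|L_j|\geq R^{3N_j/2}$ for $j\geq1$.
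Consequently, for any given $c>0$ and all sufficiently large $R$,
\begin{equation}\label{level}
|L_j|\,(c/R)^{N_j}\geq e^{N_j},\quad j\geq1.
\end{equation}
We will use this for finitely many values of $c$.
\vspace{.1in}

Our next task is to make $G$ meromorphic while keeping the directions under
control. Extend $\mu_t$ from $A$ to a Beltrami coefficient on $\C^*$ invariant
under $z\mapsto e^tz$, and lift it to the plane by the exponential map. Let
$\hat\Phi$ be the solution of the lifted Beltrami equation which fixes $0$ and
$2\pi i$. It conjugates the translations by $2\pi i$ and by $t$ to the
translations by $2\pi i$ and by $t'=\hat\Phi(t)$. The number $t'$ depends
continuously on $t$. By (\ref{small}),
\begin{equation}\label{hat}
|\hat\Phi(\tau)-\tau|\leq CR^{-1}(1+|\tau|)^3.
\end{equation}

Put $t_0=\rho^{-1}\log3$. When $\rho$ is small, (\ref{hat}) shows that the map
$t\mapsto t_0+t-t'$ sends the disc $|t-t_0|\leq1$ into itself. By Brouwer's
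theorem there is $t$ in this disc with $t'=t_0$. We fix this $t$, and put
$\lambda=e^{t_0}$. The formula $\Phi(e^\tau)=\exp\hat\Phi(\tau)$ defines a
quasiconformal homeomorphism of $\C$ with
$$\Phi(e^tz)=\lambda\Phi(z),\qquad\lambda>1,\quad\lambda^\rho=3.$$
By (\ref{hat}) again, $|\arg(\Phi(z)/z)|<\epsilon/4$ on $A$ when $\rho$ is small.

The quasiregular map $G\circ\Phi^{-1}$ is meromorphic outside a bounded set and
the sets $\lambda^j\Phi(X_j)$. The map $\Phi$ is conformal near $X_0$, and
$X_j\subset X_0$. So by (\ref{area}), the union of the sets $\lambda^j\Phi(X_j)$
has finite logarithmic area. By the Teichm\"uller--Wittich--Belinskii theorem,
there is a quasiconformal homeomorphism $\Phi_1$ of $\C$ such that
$\Phi_1(z)\sim z$ as $z\to\infty$, and
$$f=G\circ\Phi^{-1}\circ\Phi_1^{-1}$$
is meromorphic in $\C$.

Put $H_j(z)=\Phi_1(\lambda^j\Phi(z))$. The rings $H_j(A)$, $j\geq0$, cover a
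punctured neighborhood of $\infty$. For $z\in A$ and large $j$ we have
\begin{equation}\label{H}
f(H_j(z))=L_j\tilde g_{N_j}(z),\qquad
\left|\arg\frac{H_j(z)}{z}\right|<\frac\epsilon2,\qquad
|H_j(z)|\asymp\lambda^j.
\end{equation}
The constants in the last relation may depend on $t$, which is now fixed.

In $H_j(A)$ the function $f$ takes each value at most $CN_j$ times, and by
Lemma~\ref{lemma1}\,(ii) it has at least $N_j$ zeros there. Since
$N_j=N_0\lambda^{j\rho}$, the Ahlfors--Shimizu formula and the First Main Theorem
give $T(r,f)\asymp r^\rho$.
\vspace{.1in}

We prove a) with $U=\{e^{i\theta}:|\theta|<3\epsilon\}$. Let $z\in A$,
$|\arg z|\leq4\epsilon$, and let $N=N_j$ be large.

If $z\in\Omega$, then $|\Psi(z)|\leq1-c$, so $|\tilde g_N(z)|\geq c$. If
$z\in X_j$, the same bound holds by Lemma~\ref{lemma1}\,(ii), because the sector
is at a positive distance from $\sigma(\gamma_0)$. At the remaining points
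Lemma~\ref{lemma1}\,(i) applies. It gives $|\tilde g_N|\geq1/2$ in the parts
corresponding to $D_1$ and $D_\infty$, and $|\tilde g_N|\geq(c/R)^N$ in the part
corresponding to $D_0$. By (\ref{level}) and (\ref{H}),
$|f(H_j(z))|\geq e^{N_j}$ in all cases, and a) follows.
\vspace{.1in}

To prove b), we first show that
\begin{equation}\label{der}
f'(H_j(z))\to\infty\quad\mbox{as }j\to\infty,\quad
\mbox{uniformly for }z\in A\backslash(\Delta_0\cup\ldots\cup\Delta_l).
\end{equation}

Suppose that $z\in\overline\Omega$. The maps $H_j$ are conformal in a fixed
neighborhood of $\overline\Omega$, so $H_j'=O(\lambda^j)$ on $\overline\Omega$ by
Cauchy's estimate. With $m=3N_j/d$, we have
\begin{equation}\label{chain}
f'(H_j(z))\,H_j'(z)=L_j\,m\,\Psi(z)^{m-1}\Psi'(z).
\end{equation}
By (\ref{psi}) and (\ref{level}), the right side has modulus at least $e^{N_j}$.
As $N_j=3^jN_0$, this gives (\ref{der}) on $\overline\Omega$.

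Suppose now that $z\in A\backslash\overline\Omega$, and put $w=f(H_j(z))$. We may
assume that $w\neq\infty$. We claim that in the disc of radius
$|L_j|(c/R)^{N_j}$ centered at $w$ there is a continuous branch of $G^{-1}$, which
sends $w$ to $e^{jt}z$ and takes values in the union of $e^{jt}A$ and the two
adjacent rings. There are three cases.

If $N_jy(z)\leq3\pi$, the claim follows from Lemma~\ref{lemma1}\,(iii).

If $N_jy(z)>3\pi$ and $z$ corresponds to a point of $D_1$, we use the formula
$g_{N_j}=1+(\phi_1\circ\sigma^{-1})^{3N_j}$. It holds on the ring where
$|\phi_1|>s'$ and $N_jy\geq2\pi$. For large $j$ it provides a branch in the disc of
radius $|w-L_j|/2\geq|L_j|s^{3N_j}/2$.

If $N_jy(z)>3\pi$ and $z$ corresponds to a point of $D_0$ or $D_\infty$, then
$e^{jt}z$ lies in a ring between two consecutive sets $e^{it}X_i$ (here $i$ is an
index). In this ring $G$ is a constant times a power of a homeomorphism onto a
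round ring, and the values of $|G|$ on its boundary differ from $|w|$ by a factor
of at least $e^\pi$. So there is a branch in the disc of radius $|w|/2$, and
$|w|\geq|L_j|(c/R)^{N_j}$. The claim is proved.

Composing the branch with $\Phi_1\circ\Phi$, we obtain a holomorphic branch of
$f^{-1}$. By (\ref{level}) it is defined in a disc of radius $e^{N_j}$, and by
(\ref{H}) it is $O(\lambda^j)$ there. Cauchy's estimate at the center gives
$1/f'(H_j(z))=O(\lambda^je^{-N_j})$. This completes the proof of (\ref{der}).

Fix $a\in\C$. By (\ref{der}), for large $j$ all solutions of $f'=a$ in $H_j(A)$
lie in the regions $H_j(\Delta_i)$, and $|f'|>|a|$ on the boundaries of these
regions. The region $H_j(\Delta_0)$ lies in the sector $|\arg z|<\epsilon$. For
$i\geq1$, the function $f'$ is holomorphic in $H_j(\Delta_i)$, and $\Psi$ has no
zeros in $\Delta_i$. So by Rouch\'e's theorem and (\ref{chain}), the number of
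solutions in $H_j(\Delta_i)$ equals the number of zeros of $\Psi'$ in $\Delta_i$,
which does not depend on $j$. Only $O(\log r)$ of the rings $H_j(A)$ meet the disc
$|z|\leq r$. This proves b) with $V=\{e^{i\theta}:\epsilon<|\theta|\leq\pi\}$.
\vspace{.1in}

Finally, let $\rho>0$ be arbitrary. Choose an integer $M$ so large that the
construction applies with $\rho/M$ in place of $\rho$, and let $f$ be the function
it gives. Then $f(z^M)$ has characteristic $\asymp r^\rho$, and it satisfies a)
with the preimage of $U$ under $z\mapsto z^M$. Its derivative $Mz^{M-1}f'(z^M)$
tends to $\infty$ outside the preimages of the regions $H_j(\Delta_i)$. Each
component of such a preimage contains as many zeros of this derivative as
$H_j(\Delta_i)$ contains zeros of $f'$. So Rouch\'e's theorem gives b) with the
preimage of $V$. The theorem is proved.
\vspace{.1in}

Let us compare this with the positive results quoted at the beginning. In our
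function, the region where the critical points are collected is bounded partly by
the edge $\gamma_0$, which carries zeros, and partly by the edge $\gamma_\infty$,
which carries poles. The ray through $b$ enters and leaves this region across
$\gamma_\infty$. So the poles along this ray have exponent of convergence $\rho$,
which is what the hypotheses of Milloux and Zhang exclude.

In the range of growth $T(r,f)=O(\log^2r)$ of Ostrowski's theorem, a canonical
product is enough to separate the directions. Let $q>1$ be large, and
$$f(z)=z\prod_{j=0}^\infty\frac{1-z/q^j}{1-z/(2iq^j)}.$$
Then $(2iq)^{-k}f(q^kz)$ converges in $\C^*$ to a function $g$ with
$g(qz)=2iq\,g(z)$. So $f\to\infty$ outside every sector containing the positive
ray, and $f'\to\infty$ outside every union of open sectors containing the zeros
of $g'$. These zeros form two orbits of $z\mapsto qz$. For large $q$ the orbits
pass close to the roots of $z^2-4iz+2i$, which are not real. Hence $f$ and $f'$
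have no common Julia direction.

One cannot reach positive order by raising the factors of this product to growing
powers, because multiple zeros of $f$ are also zeros of $f'$. Our theorem leaves
$O(\log r)$ solutions of $f'=a$ in the directions of $V$, and we do not know
whether they can be removed. So the analogous question for Julia directions of
functions of positive order is not settled here.

\end{document}
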